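\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rk}{rk}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\V{\mathbb{V}}
\def\cH{\mathcal{H}}
\def\cP{\mathcal{P}}
\def\cM{\mathcal{M}}
\def\cL{\mathcal{L}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cO{\mathcal{O}}
\def\fa{\mathfrak{a}}
\def\ft{\mathfrak{t}}
\def\fm{\mathfrak{m}}
\def\ga{\gamma}
\def\de{\delta}
\def\ep{\epsilon}
\def\D{\Delta}
\def\bD{\overline{\Delta}}
\def\bN{\overline{\nabla}}
\def\dG{\check G}
\def\dK{\check K}
\def\dB{\check B}
\def\dO{\check O}
\def\dC{\check C}
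\def\dV{\check V}
\def\dP{\check{\mathcal P}}

\title{Modular Koszul Duality for Real Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the analogue in positive characteristic of Soergel's conjecture on Koszul duality for real groups. For every real form of a semisimple group and every odd very good prime, a block of monodromic perverse sheaves is the category of nilpotent modules over a geometric extension algebra attached to Vogan's dual block. As an application we obtain Vogan's character duality in positive characteristic.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $G$ be a complex semisimple group and let $K\subset G$ be the symmetric subgroup attached to a real form. Harish-Chandra modules with a regular integral generalised infinitesimal character are $K$-equivariant monodromic perverse sheaves on $G/U$ with complex coefficients. To each block of these, Vogan \cite{V} attached a dual block for a pair $(\dG,\dK)$. Soergel \cite{S2} conjectured that the original block is the category of nilpotent modules over an algebra
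\[
A=\Hom^\bullet_{D^b_{\dK}(\dG/\dB)}(\cL,\cL)
\]
built from the dual block. This was proved for $SO(n,1)$ by Halupczok \cite{Ha} and for quasi-split groups by Bezrukavnikov and Vilonen \cite{BV}. Ionov and Yun \cite{IY} gave a second proof for quasi-split groups.

Both sides make sense with coefficients of characteristic $p$, and Ionov and Yun expect their results to hold when $p$ is not too small. As far as we know, this has been established only for complex groups, where it is modular Koszul duality for flag varieties \cite{RSW,AR,BR}.

Our main result, Theorem \ref{main}, proves the duality for every real form, quasi-split or not, and every odd very good prime. It also says that the composition multiplicities of standard sheaves for $(G,K)$ are the ranks of the stalks of parity sheaves for $(\dG,\dK)$. In characteristic zero the corresponding identity is Vogan's theorem. In characteristic $p$ it is not available in advance, and comes out at the end of the proof.

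The main obstacle is the loss of the decomposition theorem and of purity. We get around it with the idea of McNamara \cite{Mc}, who, building on Kato \cite{Ka}, showed that evenness of stalks can be read off from the extension algebra being even and polynomial quasihereditary. We check directly that $A$ is even. We then identify its completion with the endomorphism algebra of a projective monodromic sheaf, where a heredity chain is easy to find. McNamara's argument turns this chain into information about stalks.

The identification uses a structure theorem in the style of Soergel \cite{S1}. In \cite{BV} the relevant functor is translation to the most singular point, which is zero unless the group is quasi-split. We use instead the wall supplied by Lemma \ref{wall}, on which a single family of principal series survives. On that wall the dual block lives on one orbit, so it can be computed in any characteristic.

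We do not treat $p=2$, primes that are not very good, or non-unipotent monodromy. We make no claim about the formality of $A$.

\section{Geometric setup}

Let $G$ be simply connected and semisimple, with an involution $\theta$. Let $K$ be the preimage in $G$ of the fixed points of $\theta$ in a quotient of $G$ by a $\theta$-stable central subgroup. This covers all real forms of all semisimple groups. Sheaves have coefficients in an algebraically closed field $k$ whose characteristic $p$ is odd and very good for $G$.

\subsection*{Blocks}
A \emph{parameter} $\de$ is a $K$-orbit $j_\de\colon O_\de\to G/B$ together with an irreducible equivariant local system $\chi_\de$. A Borel subgroup in $O_\de$ contains a $\theta$-stable maximal torus $T$, which gives an involution $\theta_\de$ of the root system. Its stabiliser is an extension of $T\cap K$ by a unipotent group. So $\chi_\de$ is a character of the abelian group $\pi_0(T\cap K)$, whose order is prime to $p$.

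The sheaves $j_{\de!}\chi_\de$ give a basis $\{\de\}$ of the Grothendieck group. For a simple reflection $s$, let $\pi_s\colon G/B\to G/P_s$ be the projection and put $b_s=\pi_s^*\pi_{s*}$. This operator is given by the formulas of \cite{LV} at $q=1$. They are computations on $\mathbb{P}^1$ and remain valid over $k$.

Call $s$ an \emph{ascent} of $\de$ if $\pi_s$ has finite fibres on $O_\de$. The parameters in $b_s\de$ on an orbit of dimension $\dim O_\de+1$ are then the \emph{$s$-successors} of $\de$, and $s$ is a \emph{descent} of each of them. There are three patterns:
\begin{itemize}
\item one parameter with one successor;
\item two parameters on different orbits with one common successor;
\item one parameter with two successors on the same orbit.
\end{itemize}
The \emph{cross action} of $s$ swaps, respectively, the two parameters, the two predecessors, or the two successors, and it fixes everything else. If $s$ is neither an ascent nor a descent, then it is \emph{compact} ($O_\de$ is a union of fibres) or \emph{nonparity} (the fibres meet $O_\de$ in $\C^\times$, with monodromy $-1$). Every parameter off the open orbit has an ascent. A \emph{block} is a class for the equivalence relation generated by succession.

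We need only the combinatorial part of Vogan's duality.

\begin{theorem}[{\cite{V}, see also \cite{AdC}}]
For each block $\Gamma$ of $(G,K)$ there is a pair $(\dG,\dK)$ with the dual root system, and a bijection $\de\mapsto(\dO_\de,\check\chi_\de)$ from $\Gamma$ to a block of $(\dG,\dK)$, with the following properties.
\begin{enumerate}
\item[(V1)] The involution attached to $\dO_\de$ is $\sigma_\de:=-\theta_\de$.
\item[(V2)] The bijection reverses succession and exchanges compact with nonparity. The matrix of $b_s$ on the dual block is the transpose of the matrix of $2-b_s$ in the basis $(-1)^{\dim O_\de}\de$.
\item[(V3)] In either block, the parameters on the open orbit are conjugate under the cross action.
\end{enumerate}
\end{theorem}

We fix such a block and index both sides by $\Gamma$. The Weyl group $W$ acts on $\Z\Gamma$ by $s=b_s-1$, with $b_s$ taken on the dual side. Let $d(\de)$ be the codimension of $O_\de$, and let $\Gamma_0$ be the set where $d=0$. By (V2), $\dim\dO_\de=d_0+d(\de)$ for a constant $d_0$.

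The next lemma is well known in characteristic zero. It applies equally to symmetric subgroups of Levi subgroups.

\begin{lemma}\label{clean}
If $\de$ has no descent, then $j_{\de!}\chi_\de\cong j_{\de*}\chi_\de$.
\end{lemma}

\begin{proof}
Let $E$ be the set of nonparity simple roots. The absence of descents implies that $\theta_\de$ permutes the positive roots outside the span of $E$. So the image of $O_\de$ in $G/P_E$ is a closed orbit of $\theta$-stable parabolic subgroups, and its preimage is $\overline{O_\de}$. The cone $\cF$ of $j_{\de!}\chi_\de\to j_{\de*}\chi_\de$ is killed by $\pi_{s*}$ for all $s\in E$. If $\cF\neq0$, an orbit of maximal dimension in its support has an ascent $s\in E$. Then $\pi_{s*}\cF\ne0$, a contradiction.
\end{proof}

\subsection*{Roots}
Let $\ft=X^*(T)\otimes k$. Let $\Phi$ be the roots of $\dG$, viewed as linear forms on $\ft$, and let $\Pi$ be the simple roots, which we identify with the simple reflections. Let $\fa_\de\subset\ft$ be the fixed space of $\sigma_\de$. Write $R$ and $S_\de$ for the completions of $k[\ft]$ and $k[\fa_\de]$ at the origin. For $\de\in\Gamma_0$ these do not depend on $\de$, and we write $\sigma$, $\fa$ and $S$.

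Let $I=\{\alpha\in\Pi\mid\sigma\alpha=-\alpha\}$, the black nodes of the Satake diagram of $(G,\theta)$. Let $W^I$ be the set of minimal representatives of $W/W_I$. We use the following facts from \cite{Ar}.
\begin{itemize}
\item The involution $\sigma$ permutes $\Phi^+\setminus\Phi_I$, and $\langle\sigma\alpha,\alpha^\vee\rangle\in\{-1,0,2\}$ for $\alpha$ in this set.
\item The group $N=\{u\in W^I\mid u\sigma=\sigma u\}$ preserves $I$ and is the restricted Weyl group.
\item Say $H\subset\Pi$ has \emph{rank one} if it is obtained from $I$ by adding one white node, or two joined by an arrow. Then $N\cap W_H=\{1,r\}$. These elements $r$ are the simple reflections of $N$.
\end{itemize}
For a reflection $r\in N$, let $\alpha_r\in S$ be a linear equation of its fixed hyperplane in $\fa$.

\begin{lemma}\label{roots}
The pointwise stabiliser of $\fa$ in $W$ is $W_I$. If $w\in W^I$ and $w\fa=\fa$, then $w\in N$. If $\fa\subset\fa_\de$, then $\de\in\Gamma_0$.
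\end{lemma}

\begin{proof}
A root $\alpha\notin\Phi_I$ takes the value $1$, $2$ or $4$ on $\alpha^\vee+\sigma\alpha^\vee$, so it is nonzero on $\fa$. As $p$ is very good, pointwise stabilisers are generated by reflections \cite{St}. This proves the first claim.

In the second, $w$ normalises $W_I$. So $w\sigma w^{-1}\sigma$ lies in $W_I$ and acts trivially on $\Phi_I$, hence is trivial.

In the third, $\sigma_\de\sigma\in W_I$, so $\theta_\de$ makes all of $\Phi^+\setminus\Phi_I$ negative. Thus $O_\de$ lies over the open orbit in $G/P_I$, whose preimage is a single orbit.
\end{proof}

\begin{lemma}\label{wall}
There is a rational weight $\lambda$ which is the only strictly $I$-dominant element of its $W$-orbit. It satisfies $\sigma\lambda=-\lambda$.
\end{lemma}

\begin{proof}
We may treat the simple factors separately. If $I=\emptyset$, take $\lambda=0$. If $I=\Pi$, take any regular dominant weight. The remaining classical cases are checked by inspection from the following table.
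\[
\begin{array}{l|l|l}
G&I&\lambda\\ \hline
A_{2m-1}&A_1^m&(1,0,1,0,\ldots,1,0)\\
A_{n}&A_{m-1}&(1,\ldots,1;\ m,m-1,\ldots,1;\ 1,\ldots,1)\\
B_n&B_m&(0,\ldots,0;\ m,m-1,\ldots,1)\\
C_{2q+m}&A_1^q\times C_m&(1,-1,\ldots,1,-1;\ m,m-1,\ldots,1)\\
D_n&D_m&(0,\ldots,0;\ m-1,\ldots,1,0)\\
D_n&A_1^{\lfloor n/2\rfloor}&(1,-1,1,-1,\ldots)
\end{array}
\]
For $(F_4,B_3)$ take $(0;3,2,1)$. This is a Weyl vector for the long roots, so it is fixed by triality and its orbit consists of its signed permutations.

For $(E_n,D_4)$ and $(E_7,A_1^3)$, the Weyl vector $\rho_I$ of $I$ is integral, and we take $\lambda=\rho_I$. Every other strictly $I$-dominant integral weight is longer.

For $(E_6,A_3)$ take the integral weight $\lambda=\rho_I+\frac12(\omega_1-\omega_6)$, of squared length $5+\frac13$. A strictly $I$-dominant conjugate $\mu$ must project to $\rho_I$ on the span of $I$. Then $\mu-\lambda$ lies in the root lattice and has squared length at most $\frac43$, so it is zero.

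By uniqueness, $N$ fixes $\lambda$, hence also $\lambda+\sigma\lambda$. The restricted Weyl group of a semisimple group has no nonzero invariant vector, so $\lambda+\sigma\lambda=0$.
\end{proof}

From now on $H$ denotes either $\Pi$ or a subset of rank one. Let $\mu$ be the $H$-dominant element of $W_H\lambda$, and let $W_J$ be its stabiliser in $W_H$. Let $x$ and $y$ be the shortest and longest elements of $W_H$ taking $\lambda$ to $\mu$. We suppress the dependence of $J$, $x$ and $y$ on $H$. We have $W_Jx\subset W^I$. If $z\in W_H$ is longest in $W_Jz$, then $z\in W^I$ exactly when $z^{-1}\mu$ is strictly $I$-dominant. Hence
\begin{equation}\label{unique}
z\in W_H\text{ is longest in }W_Jz\text{ and }z\in W^I\quad\Longleftrightarrow\quad z=y.
\end{equation}

\subsection*{The Hecke category}
A graded algebra is \emph{polynomial quasihereditary} \cite{Kl} if it has a finite chain of idempotent ideals with the following property. Each layer is a sum of copies of one indecomposable projective module for the corresponding quotient algebra, and this module is free of finite rank over its endomorphism ring, which is a polynomial ring. These modules are the \emph{standard} modules.

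Let $\cH$ be the monoidal category of even complexes \cite{JMW} on $\dB\backslash\dG/\dB$, with morphism spaces $\prod_i\Hom(\cF,\mathcal G[i])$. Its indecomposable objects are denoted $B_w$. Its Grothendieck ring is $\Z W$, and we write $b$ for the class of $B$, so that $b_s=1+s$. Define $\cH_J$ in the same way on $\check P_J\backslash\dG/\dB$, and let $\pi$ be the projection. The indecomposable objects $D_z$ of $\cH_J$ are indexed by the longest coset representatives, and $\pi^*D_z=B_z$. We write $D^\vee$ for the two-sided adjoint of $D$.

The extension algebras of these categories are polynomial quasihereditary, and their standard modules are represented by the $*$-extensions of the constant sheaves on the cells \cite[Theorem 4.7]{Mc}. We use two consequences.
\begin{enumerate}
\item[(H1)] Modulo maps factoring through the $D_{z'}$ with $z'<z$, every endomorphism of $D_z$ is right multiplication by an element of $R$.
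\item[(H2)] Let $T_s$ be the complex $1\to B_s$ in degrees $-1,0$, and let $T_w$ be the product of these along a reduced word. Then $T_w$ is a projective resolution of a standard module. So up to homotopy it lies in degrees $\le0$ and has $B_w$ in degree $0$.
\end{enumerate}
The $T_w$ are Rouquier's invertible complexes \cite{Ro}. The left action of $f\in R$ on $T_w$ is homotopic to the right action of $w^{-1}f$. We have $B_sT_s\simeq B_s$, and $B_sT_w\simeq T_wB_t$ when $sw=wt>w$.

\subsection*{The main theorem}
Let $\cM$ be the category of $K$-equivariant perverse sheaves on $G/U$ whose composition factors are pulled back from $G/B$. The maps $j_\de$ are affine \cite{HMSW}. So the $!$-extension, intermediate extension and $*$-extension of $\chi_\de$ pull back to objects $\bD(\de)$, $L(\de)$ and $\bN(\de)$ of $\cM$. Let $\cM_\Gamma$ be the Serre subcategory generated by the $L(\de)$ with $\de\in\Gamma$.

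For $\ga\in\Gamma_0$, the local system $\check\chi_\ga$ is clean by (V2) and Lemma \ref{clean}. Let $\dC_\ga$ be its extension by zero. We let $\cH$ act on the left of $D^b_{\dK}(\dG/\dB)$, with $B_s$ acting as $\pi_s^*\pi_{s*}$, and put
\[
\cL=\bigoplus_{w\in W,\ \ga\in\Gamma_0}B_w\dC_\ga,\qquad A=\Hom^\bullet(\cL,\cL).
\]
An $A$-module is \emph{nilpotent} if it is finite dimensional and is killed by all elements of large degree.

\begin{theorem}\label{main}
\begin{enumerate}
\item Up to shift, the indecomposable summands of $\cL$ are parity sheaves $\cE_\de$, one for each $\de\in\Gamma$, where $\cE_\de$ is supported on the closure of $\dO_\de$ and restricts to $\check\chi_\de$. The algebra $A$ is polynomial quasihereditary.
\item The category $\cM_\Gamma$ is equivalent to the category of nilpotent right $A$-modules, compatibly with the actions of $\cH$. The pro-projective cover of $L(\de)$ corresponds to the completion of $\Hom^\bullet(\cL,\cE_\de)$.
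\item For all $\de,\ep\in\Gamma$,
\[
[\bD(\ep):L(\de)]=\sum_i\big[H^i(\cE_\de)|_{\dO_\ep}:\check\chi_\ep\big].
\]
\end{enumerate}
\end{theorem}

\section{A structure theorem}

In this section $\cP$ is an idempotent complete $R$-linear category with finitely generated morphism spaces, an action of $\cH$, and objects $C_\ga$ for $\ga\in\Gamma_0$. We regard $\cP$ as the category of projective objects in its category of modules, on which $\cH$ acts by exact functors. Primes of $S$ are regarded as primes of $R$. We assume the following.
\begin{itemize}
\item[$(\spadesuit)_1$] Every object is a summand of a sum of objects $BC_\ga$. We have $B_sC_\ga=0$ for $s\in I$. The action of $R$ identifies $\End(C_\ga)$ with $S$, and $\Hom(C_\ga,C_\de)=0$ for $\ga\neq\de$.
\item[$(\spadesuit)_2$] For $w\in W^I$, the complex $T_wC_\ga$ is a resolution of a module $M_{\ga,w}$ which is free over $S=\End(C_\ga)$.
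\item[$(\spadesuit)_3$] For $u\in N$ there is an element $u\ga\in\Gamma_0$ and a map $C_{u\ga}\to M_{\ga,u}$ which is an isomorphism at the generic point of $\fa$. If $u$ is a simple reflection of $N$, it is an isomorphism at every height one prime of $S$ except possibly $(\alpha_u)$.
\end{itemize}
In particular $\Hom(X,BC_\ga)=\Hom(B^\vee X,C_\ga)$ is free over $\End(C_\ga)$. All ranks refer to this action.

Give $\Z W\otimes_{W_I}\mathrm{sgn}$ the orthonormal basis $m_w=w\otimes1$, $w\in W^I$.

\begin{lemma}\label{generic}
At the generic point of $\fa$, every object of $\cP$ is a direct sum of objects $C_\de$. For $B\in\cH$,
\[
\rk\Hom(BC_\ga,C_\de)=\sum_{u\in N,\ u\ga=\de}\langle b\,m_1,m_u\rangle.
\]
\end{lemma}

\begin{proof}
If $sw\notin W^I$, then $sw=wt$ with $t\in I$, so $B_sM_{\ga,w}=0$. Otherwise $B_sM_{\ga,w}$ is filtered by $M_{\ga,w}$ and $M_{\ga,sw}$. So if $B$ is a product of objects $B_s$, then $BC_\ga$ is filtered by the $M_{\ga,w}$ with multiplicities $\langle b\,m_1,m_w\rangle$.

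The module $M_{\ga,w}$ is supported on $w\fa$. By Lemma \ref{roots} it vanishes at the generic point of $\fa$ unless $w\in N$, in which case it becomes the projective object $C_{w\ga}$. Both claims follow for such $B$, and hence in general.
\end{proof}

Define $\cP_J$ to be the idempotent completion of the category whose objects are the symbols $DX$, for $D\in\cH_J$ and $X\in\cP$, with
\[
\Hom(DX,D'X')=\Hom(X,(D^\vee D')X').
\]
Composition uses the counit $D'D'^\vee\to1$. There is a functor $\pi^*\colon\cP_J\to\cP$. As $R$ is free over $R^{W_J}$ \cite{De}, we have
\[
\Hom(\pi^*X,\pi^*Y)=R\otimes_{R^{W_J}}\Hom(X,Y).
\]
So $\pi^*$ takes distinct indecomposable objects to distinct indecomposable objects.

Put $V^H_\ga=D_yC_\ga$. This is an object of $\cP_J$ with an action of $S$, and it is nonzero because $B_yC_\ga$ surjects onto $M_{\ga,y}$. We omit $H$ when $H=\Pi$. By \eqref{unique}, $D_zC_\ga=0$ for all other $z\in W_H$. Together with (H1), this gives an isomorphism
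\begin{equation}\label{omega}
DC_\ga\cong\omega(D)\otimes_SV_\ga^H,
\end{equation}
natural in objects $D\in\cH_J$ supported on $W_H$. Here $\omega(D)$ is obtained from $\Hom(D_y,D)$ by dividing by the maps that factor through the other $D_z$ and tensoring with $S$. It is a free $S$-module which does not depend on $\cP$ or $\ga$.

Let $F$ be the fraction field of $S$. For $u\in N$, a map $\psi$ is \emph{$u$-linear} if $\psi f=u(f)\psi$ for all $f\in S$.

\begin{lemma}\label{basis}
The space $F\otimes_S\Hom(V^H_\ga,V^H_\de)$ has a basis $\{\psi_u\}$ indexed by the $u\in N\cap W_H$ with $u\ga=\de$, where $\psi_u$ is $u$-linear and generically invertible. In particular $(u,\ga)\mapsto u\ga$ is an action of $N$ on $\Gamma_0$.
\end{lemma}

\begin{proof}
By Lemma \ref{wall}, the $W_J$-invariants in the span of the $m_w$ with $w\in W_H$ are spanned by $m=\sum_{v\in W_J}m_{vx}$. Comparing coefficients of $m_y$ gives $b_ym_1=m$. For $u\in N\cap W_H$, the assignment $m_1\mapsto m_u$ extends to an equivariant isometry, so $b_ym_u=\pm m$.

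The complex $D_yT_uC_\ga=\omega(D_yT_u)\otimes_SV^H_\ga$ resolves the $S$-free module $D_yM_{\ga,u}$. Therefore $\omega(D_yT_u)$ resolves a free module, whose rank is the sign above. So the sign is $+$, and $D_yM_{\ga,u}\cong V^H_\ga$ compatibly with $S$. Now $(\spadesuit)_3$ provides $\psi_u$.

These elements are linearly independent because $N$ acts faithfully on $S$. They span, because by Lemma \ref{generic}
\[
|W_J|\rk\Hom(V^H_\ga,V^H_\de)=\sum_{u\ga=\de}\langle b_ym_1,b_ym_u\rangle
=|W_J|\cdot\#\{u\in N\cap W_H\mid u\ga=\de\}.\qedhere
\]
\end{proof}

Take $H=\Pi$. For $X\in\cP$, let $\V X\colon\cH_J\to\cP_J$ be the functor $D\mapsto DX$.

\begin{theorem}\label{struktur}
The functor $\V$ is fully faithful.
\end{theorem}

\begin{proof}
We have $\V(BX)(D)=\V X(DB)$. So by adjunction it is enough to consider maps from $X$ to $C=C_\de$. Put $E=D_y^\vee D_y$. As $\V C$ vanishes on $D_z$ for $z\ne y$, there are maps
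\[
\Hom(X,C)\to\Hom(\V X,\V C)\hookrightarrow\Hom(D_yX,D_yC)=\Hom(X,EC),
\]
whose composite is induced by the unit $C\to EC$.

We claim that the unit is a split injection of $S$-modules. Let $\overline C=k\otimes_SC$ and let $Z$ be the kernel of $\overline C\to E\overline C$. The unit vanishes on $Z$, but becomes a split injection after applying $B_y$. Hence $B_yZ=0$. By (H2), $T_yZ$ has cohomology only in negative degrees. By $(\spadesuit)_2$, $T_y\overline C$ has cohomology only in degree zero. Therefore
\[
\Hom(Z,\overline C)=\Hom(T_yZ,T_y\overline C)=0.
\]
So $Z=0$. As $C$ and $EC$ are free over the local ring $S$, the claim follows.

Thus $\Hom(X,C)$ is a direct summand of the torsion-free module $\Hom(\V X,\V C)$, and it remains to compare ranks. Both are $R$-linear functors of $X$, so by Lemma \ref{generic} we may take $X=C_\ga$. By \eqref{omega}, $\Hom(\V C_\ga,\V C_\de)$ consists of the $S$-linear maps $V_\ga\to V_\de$. By Lemma \ref{basis}, its rank is $1$ if $\ga=\de$ and $0$ otherwise.
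\end{proof}

\begin{corollary}\label{reconstruct}
Let $(\cP,C_\ga)$ and $(\cP',C'_\ga)$ both satisfy $(\spadesuit)$. Let $\Psi\colon\cP_J\to\cP'_J$ be an equivalence with $\Psi V_\ga\cong V'_\ga$ compatibly with $S$, for all $\ga$. Then there is an $R$-linear equivalence $\kappa\colon\cP\to\cP'$ which commutes with $\cH$, sends $C_\ga$ to $C'_\ga$, and satisfies $D\kappa X\cong\Psi DX$.
\end{corollary}

\begin{proof}
By \eqref{omega}, $\Psi\circ\V C_\ga\cong\V C'_\ga$. Precomposing with $B\in\cH$ shows that $\Psi$ matches the essential images of the two functors $\V$.
\end{proof}

\section{Monodromic sheaves have standard flags}

We now show that the projective monodromic sheaves have standard flags and satisfy $(\spadesuit)$.

By \cite{BR}, the free-monodromic tilting sheaves on $U\backslash G/U$ form a monoidal category equivalent to that of Soergel bimodules over the completed group algebra of $X_*(T)$. (An isogeny of degree prime to $p$ does not affect this statement.) By \cite{RW,Ab}, $\cH$ is equivalent to the category of Soergel bimodules over $R$.

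We identify the two rings as in \cite{AR}. Up to isogeny, the dual group over $k$ has a representation with nondegenerate trace form \cite[I.5]{SS}. Orthogonal projection to the Lie algebra gives a $W$-equivariant map from its torus to $\ft$, with differential the identity. Since $p\neq2$, we may average this map to make it $\sigma$-equivariant as well.

Hence $\cH$ acts by convolution on monodromic complexes. The functor $B_s$ is t-exact, as its kernel has both a standard and a costandard flag. It acts on the Grothendieck group of $\cM$ by $2-b_s$.

The quotient by $K$ of the preimage of $O_\de$ in $G/U$ is homotopy equivalent to the torus $T/(T\cap K)$. Local systems on it with all constituents $\chi_\de$ are the same as $S_\de$-modules of finite length. Let $\D(\de)$ be the pro-object of $\cM$ formed by the $!$-extensions of the modules $S_\de/\fm^n$. It has endomorphism ring $S_\de$ and is free over it, with reduction $\bD(\de)$. If $O_\de$ is open in a closed $K$-stable subset, then $\D(\de)$ is the projective cover of $L(\de)$ among sheaves supported on that subset.

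Put $C_\ga=\D(\ga)$ for $\ga\in\Gamma_0$, and let $\cP$ be the category of summands of sums of the projective pro-objects $BC_\ga$. If $\ep$ is an $s$-successor of $\de$, then $L(\ep)$ occurs in $B_sL(\de)$, as one sees from the leading terms in the Grothendieck group. By induction, the projective cover $P(\de)$ of $L(\de)$ satisfies
\begin{equation}\label{length}
P(\de)\text{ is a summand of some }B_{s_1}\cdots B_{s_n}C_\ga\text{ with }n=d(\de).
\end{equation}
It follows that $L(\de)$ occurs in no $\bD(\ep)$ from another block. So $\cM_\Gamma$ is stable under $\cH$, and it is the category of finite dimensional modules over $\cP$. For $X\in\cP$ put
\[
[X]=\sum_{\de\in\Gamma}\dim\Hom(X,\bD(\de))\,\de\in\Z\Gamma.
\]
Then $[C_\ga]=\ga$, and $[BX]=b[X]$ by (V2).

The proof of the next result is that of \cite[\S3.2]{BGS}. For $X\in\cP$, let $X_n$ be the largest quotient of $X$ supported in codimension at least $n$.

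\begin{proposition}\label{flag}
The kernel of $X_n\to X_{n+1}$ is a direct sum of objects $\D(\de)$ with $d(\de)=n$. The multiplicity of $\D(\de)$ is $\dim\Hom(X,\bN(\de))$.
\end{proposition}

\begin{proof}
Work with sheaves supported in codimension at least $n$. For $i=1,2$, the group $\Ext^i(\D(\de),\bN(\ep))$ injects into the direct limit of the corresponding morphism spaces in the equivariant derived category. This limit vanishes by adjunction when $O_\de\neq O_\ep$. When $O_\de=O_\ep$ it is the higher cohomology of a lattice with coefficients in an injective module, so it vanishes again.

By descending induction, $X_{n+1}$ has a standard flag. So the kernel $Y$ of $X_n\to X_{n+1}$ satisfies $\Ext^1(Y,\bN(\ep))=0$. Its projective cover $Y'$ is a sum of objects $\D(\de)$ with $d(\de)=n$. Every map $Y'\to\bN(\ep)$ factors through the head of $Y'$, hence through $Y$. Thus the kernel of $Y'\to Y$ has no nonzero map to any $\bN(\ep)$, and so it is zero. The multiplicities are found by applying $\Hom(-,\bN(\de))$.
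\end{proof}

Let $\Omega_H\subset G/B$ be the preimage of the open $K$-orbit in $G/P_H$. If $B$ is supported on $W_H$, then
\begin{equation}\label{support}
\Hom(BC_\ga,Y)=0\quad\text{whenever $Y$ is supported off }\Omega_H,
\end{equation}
because $B^\vee Y$ is also supported off $\Omega_H$.

\begin{proposition}
The category $\cP$ satisfies $(\spadesuit)$.
\end{proposition}

\begin{proof}
The roots in $I$ are compact for each $\ga\in\Gamma_0$, which gives $(\spadesuit)_1$.

For $(\spadesuit)_2$ it is enough to show that $T_w\bD(\ga)$ has cohomology only in degree zero. The cone of $1\to B_s$ is the costandard kernel. So by induction on length, we must show that the convolution of $\bD(\ga)$ with the perverse costandard kernel of $w\in W^I$ is perverse. We may compute on $G/B$. This convolution is right t-exact, which gives one bound.

For the other, choose $B$ in the open orbit. The group $M=K\cap P_I$ is reductive and the open orbit is $K\times^MP_I/B$. Let $a\colon K\times^MG/B\to G/B$ be the action map. Our convolution is obtained by applying $a_!$ to the $*$-extension of a shifted local system on $K\times^MP_Iw^{-1}B/B$. The $*$-extension is left t-exact. So is $a_!$, because $K/M$ is affine. This proves $(\spadesuit)_2$.

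For $(\spadesuit)_3$, let $u\in N\cap W_H$. Let $\mathfrak p$ be the zero ideal of $S$ or, if $H$ has rank one and $u\neq1$, a height one prime other than $(\alpha_u)$. By \eqref{support}, the terms of $T_uC_\ga$ are filtered by objects $\D(\de)$ with $O_\de\subset\Omega_H$. For such $\de$ we have $\sigma_\de\in W_H\sigma$, so $\fa_\de$ contains the $W_H$-fixed vectors in $\fa$. If $\de\notin\Gamma_0$, then $\fa_\de\cap\fa$ is a proper subspace of $\fa$ by Lemma \ref{roots}, and in rank one it is the hyperplane $\alpha_u=0$. So $\D(\de)_{\mathfrak p}=0$.

Thus at $\mathfrak p$ the terms of $T_uC_\ga$ are sums of objects $C_\de$, and
\[
\bigoplus_{\de\in\Gamma_0}\Hom(C_\de,M_{\ga,u})\otimes_SC_\de\to M_{\ga,u}
\]
is an isomorphism at $\mathfrak p$. The multiplicity spaces are free. As $T_u$ is invertible, $\End(M_{\ga,u})=S$. So exactly one multiplicity space is nonzero, and it has rank one.
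\end{proof}

\section{The extension algebra is even}

Let $\dP$ be the category of summands of sums of even shifts of $\cL$, with morphism spaces completed as for $\cH$. Then $\dP_J$ is the corresponding category of complexes on $\dG/\check P_J$. By the computations on $\mathbb P^1$ and the cleanness of $\dC_\ga$, only parameters in $\Gamma$ occur in the stalks and costalks of objects of $\dP$. Write $[\cF]\in\Z\Gamma$ for the class of $\cF$ in the Grothendieck group.

Fix $\ga\in\Gamma_0$. Choose $\dB\in\dO_\ga$ and a maximal torus $\check T\subset\dB$ stable under the involution. Put $T_K=\check T\cap\dK$ and $T_0=T_K^\circ$, and write $\chi$ for $\check\chi_\ga$. The completion of $H^\bullet_{T_0}(\mathrm{pt})$ is $S$.

Let $\nabla_w$ be the $*$-extension of the constant sheaf on the Bruhat cell of $w$, and let $X_w=\dB w^{-1}\dB/\dB$. Adjunction gives
\begin{equation}\label{adj}
\Hom^\bullet(\cF,\nabla_w\dC_\ga)=\Hom^\bullet_{T_K}(\cF|_{X_w},\chi).
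\end{equation}
The sum of the coroots of $\Phi^+\setminus\Phi_I$ is a cocharacter of $T_0$. For $w\in W^I$, the cell $X_w$ is the attracting set of the point $p_w=w^{-1}\dB$ under this cocharacter.

\begin{proposition}\label{even}
The algebra $A$ is concentrated in even degrees, and $\dP$ satisfies $(\spadesuit)$.
\end{proposition}

\begin{proof}
Condition $(\spadesuit)_1$ follows from cleanness and the fact that the roots in $I$ are nonparity.

We claim that \eqref{adj} is even and free over $H^\bullet_{T_0}(\mathrm{pt})$ for $\cF\in\dP$ and $w\in W^I$. First take $\cF=\dC_\de$. If $X_w$ misses its support, there is nothing to prove. Otherwise $p_w$ lies in the support, so the parabolic subgroup $w^{-1}\check P_Iw$ is stable under the involution. As $\sigma=-1$ on $\Phi_I$, this forces $w^{-1}\Phi_I=\Phi_I$, and then $p_w\in\dO_\de$. The intersection of $X_w$ with the support is now the attracting set of $p_w$ in the smooth variety $\dO_\de$, which is an affine space. The Thom isomorphism proves the claim in this case.

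For $sw>w$ there is a triangle
\begin{equation}\label{tri}
\nabla_w\dC_\ga[-2]\to B_s\nabla_w\dC_\ga\to\nabla_{sw}\dC_\ga\xrightarrow{+1},
\end{equation}
and $B_s\nabla_{sw}\cong B_s\nabla_w$. The middle term vanishes if $sw\notin W^I$. So if $B$ is a product of objects $B_s$, then $B^\vee\nabla_w\dC_\ga$ is an iterated extension of even shifts of objects $\nabla_z\dC_\ga$ with $z\in W^I$. The long exact sequences for $\Hom^\bullet(\dC_\de,-)$ break up by parity. The claim follows for $\cF=B\dC_\de$, and hence in general.

Taking $w=1$ shows that $A$ is even. Also, $\Hom^\bullet(\cL,-)$ turns \eqref{tri} into a short exact sequence when $sw\in W^I$. This gives $(\spadesuit)_2$, with $M_{\ga,w}$ represented by $\nabla_w\dC_\ga$.

Finally let $u\in N$. The inclusion of $p_u$ in $X_u$ gives a natural map
\[
\Hom^\bullet_{T_K}(\cF_{p_u},\chi)\to\Hom^\bullet_{T_K}(\cF|_{X_u},\chi).
\]
The third term of the long exact sequence is a module over $H^\bullet_{T_0}(X_u\setminus p_u)$. So the map is an isomorphism after inverting the Euler class of $X_u$. This class is a product of roots outside $\Phi_I$, so it is nonzero. When $u$ is simple in $N$ it is a scalar multiple of a power of $\alpha_u$. In particular the parameter given by $(p_u,\chi)$ occurs in a stalk of $\cL$, so it lies in $\Gamma$. Its involution is $\sigma$, so it is an element $u\ga$ of $\Gamma_0$. The source of our map is $\Hom^\bullet(\cF,\dC_{u\ga})$, and $(\spadesuit)_3$ follows.
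\end{proof}

A complex on the classifying space of a torus with free cohomology is a sum of shifts of the constant sheaf. So in both $\cP$ and $\dP$,
\begin{equation}\label{ranks}
\rk\Hom(X,BC_\ga)\text{ is the coefficient of $\ga$ in }[B^\vee X].
\end{equation}
In particular the two actions of $N$ on $\Gamma_0$ agree.

Next we compute $\dV^H_\ga$. Let $j\colon\cO\to\dG/\check P_J$ be the $\dK$-orbit of $\pi(p_x)$. Let $K_\ga^H$ be the intersection of $\dK$ with the Levi subgroup whose roots are those in $\Phi_H$ vanishing on $\lambda$.

The parabolic subgroup $\check P_H$ is stable under the involution, so $Z=\dK\check P_H/\check P_J$ is closed. Since $\sigma\lambda=-\lambda$, the parabolic subgroup defined by $\lambda$ in the Levi subgroup of $\check P_H$ is opposite to its image. Hence $\cO$ is open in $Z$, and the stabiliser of $\pi(p_x)$ is an extension of $K^H_\ga$ by a unipotent group.

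Since $\lambda$ is $I$-regular, $T_0$ is a maximal torus of $K^H_\ga$ with centraliser $T_K$. The list of symmetric pairs shows that an odd torsion prime of $(K^H_\ga)^\circ$ is bad for $G$. So $p$ is not a torsion prime of this group.

An irreducible local system $\rho$ on $\cO$ remains irreducible on the open orbit of $\pi^{-1}\cO$, and it is determined by the parameter $\de(\rho)$ obtained there. Thus $\pi_0(K_\ga^H)$ is abelian of order prime to $p$. Let $\Xi^H_\ga$ be the set of its characters which extend $\chi$. Let $W^H_\ga$ be the Weyl group of $(K^H_\ga)^\circ$, acting on $\fa$.

\begin{proposition}\label{dualwall}
\begin{enumerate}
\item The object $\dV^H_\ga$ is the sum of $|W^H_\ga|$ even shifts of each $j_*\rho$ with $\rho\in\Xi^H_\ga$. Each of these $\rho$ is clean, and $\Hom(j_*\rho,\dV^H_\ga)$ has rank one.
\item The group $W^H_\ga$ is a normal subgroup of index $|\Xi^H_\ga|$ in the stabiliser of $\ga$ in $N\cap W_H$.
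\item For $u\in N\cap W_H$, we have $\dV^H_{u\ga}\cong\dV^H_\ga$ and $W^H_{u\ga}=uW^H_\ga u^{-1}$.
\item If $N\cap W_H=\{1,r\}$ and $r\in W_\ga^\Pi$, then $\Xi^H_\ga$ has one element.
\end{enumerate}
\end{proposition}

\begin{proof}
The cone of $D_y\to\pi_*\nabla_x$ lies in the triangulated category generated by the $D_z$ with $z<y$, and these kill $\dC_\ga$. So $\dV^H_\ga=\pi_*\nabla_x\dC_\ga$. The cell $\pi(X_x)$ lies in $Z$ and contracts to a point of $\cO$, so it lies in $\cO$. By \eqref{adj},
\[
\dV^H_\ga\cong j_*a_*\chi,\qquad a\colon[\mathrm{pt}/T_K]\to[\mathrm{pt}/K_\ga^H].
\]
The same applies to the Verdier dual, so the extension is clean. The complex $a_*\chi$ is even. As $p$ is not a torsion prime, it is the sum of its cohomology sheaves, as in \cite[Lemma 3.5]{Mc}. Its stalk is $H^\bullet(K^H_\ga/T_K,\chi)$, which contains each $\rho\in\Xi^H_\ga$ with multiplicity $|W^H_\ga|$. Adjunction gives the rank, proving (1).

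The normaliser of $T_0$ in $K_\ga^H$ fixes $\chi$, so it acts on $a_*\chi$ by semilinear automorphisms. By Lemma \ref{basis}, its quotient by $T_K$ embeds in the stabiliser of $\ga$. This quotient has order $|\Xi^H_\ga||W^H_\ga|=\rk\End(\dV^H_\ga)$, so it is the whole stabiliser. This proves (2).

Let $\de=u\ga$. As $\Hom(\dV^H_\ga,\dV^H_\de)\ne0$, the orbit $\cO$ is the same for $\ga$ and $\de$, and some $\rho$ extends both characters. The two maximal tori are conjugate under the identity component of the stabiliser of a point of $\cO$. Conjugation matches the characters and the Weyl groups, and gives a semilinear isomorphism $\dV^H_\ga\cong\dV^H_\de$. Now (3) follows from Lemma \ref{basis} and the normality in (2).

In (4), $r$ is the reflection in a root of $K^\Pi_\ga$. The corresponding root subgroup centralises the $r$-fixed subtorus of $T_0$, so it lies in $K^H_\ga$. Thus $|W^H_\ga|=2$, and (2) applies.
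\end{proof}

\section{Comparison of the two sides}

We first transport Proposition \ref{dualwall} to the monodromic side. At this stage we know only that the two Grothendieck groups match.

\begin{lemma}\label{monowall}
For $\rho\in\Xi^H_\ga$ there are distinct indecomposable objects $Q_\rho\in\cP_J$ with $\pi^*Q_\rho=P(\de(\rho))$. The object $V^H_\ga$ is the sum of $|W^H_\ga|$ copies of each, and $\Hom(Q_\rho,V^H_\ga)$ has rank one.
\end{lemma}

\begin{proof}
By Proposition \ref{dualwall},
\begin{equation}\label{class}
[\pi^*V^H_\ga]=b_y\ga=|W^H_\ga|\sum_{\rho\in\Xi^H_\ga}[\pi^*j_!\rho].
\end{equation}
Let $Q$ be an indecomposable summand of $V^H_\ga$ and write $\pi^*Q=P(\ep)$. Classes of objects of $\cP$ have nonnegative coefficients, so $[P(\ep)]$ is supported on $\pi^{-1}\cO$. It is $W_J$-invariant, so it is a rational multiple of its image under $\pi^*\pi_*$. Hence it is a linear combination of classes $[\pi^*j_!\rho]$. Looking at the open orbit of $\pi^{-1}\cO$, the coefficient of $[\pi^*j_!\rho]$ is $[\bD(\de(\rho)):L(\ep)]$.

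On the dual side $\de(\rho)$ has no ascent in $H$. So by (V2) it has no descent in $H$ on $G/B$. By Lemma \ref{clean} for the Levi subgroup of $P_H$, the restriction of $\bD(\de(\rho))$ to $\Omega_H$ is simple or zero. By \eqref{support}, $O_\ep\subset\Omega_H$. So the coefficient is $1$ if $\ep=\de(\rho)$ and $0$ otherwise.

As $[P(\ep)]\neq0$, we get $\ep=\de(\rho)$ and $[P(\ep)]=[\pi^*j_!\rho]$ for some $\rho$. The multiplicities now follow from \eqref{class}, and the ranks from \eqref{ranks}.
\end{proof}

The next argument applies to both $\cP$ and $\dP$, with $Q_\rho=j_*\rho$ in the second case. There are no maps between the objects $V_\ga$ from different $N$-orbits, so we fix one orbit. The objects $V_\ga$ in this orbit all have the same indecomposable summands $Q_1,\ldots,Q_n$, which we number in the same way on both sides.

Choose a generator $e_\ga$ of $\Hom(Q_1,V_\ga)$ for each $\ga$. Rescale the elements of Lemma \ref{basis} so that $\psi_ue_\ga=e_{u\ga}$. Then $\psi_u\psi_v=\psi_{uv}$.

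\begin{proposition}\label{integral}
Each $\psi_u$ is an isomorphism $V_\ga\to V_{u\ga}$. If $r$ is a reflection in $W_\ga$, then $\alpha_r^{-1}(1-\psi_r)\in\End(V_\ga)$.
\end{proposition}

\begin{proof}
By Proposition \ref{dualwall}(3) it is enough to treat a simple reflection $r$ of $N$. Let $H$ be the corresponding subset of rank one.

By Theorem \ref{struktur} there is an object $D$ of the singular Hecke category attached to $\Pi$ with $D\pi^*V^H_\ga\neq0$. By \eqref{omega}, $D\pi^*V^H_\ga\cong V_\ga^{\oplus m}$ compatibly with $S$, where $m>0$ does not depend on $\ga$. So an $r$-linear isomorphism $V^H_\ga\to V^H_{r\ga}$ induces an $r$-linear isomorphism $\iota\colon V_\ga^{\oplus m}\to V_{r\ga}^{\oplus m}$. By Lemma \ref{basis}, $\iota=c\psi_r$ for a matrix $c$ over $F$. Evaluating on $e_\ga$ shows that $c\in GL_m(S)$, so $\psi_r$ is an isomorphism. If moreover $r\ga=\ga$ and $\iota\equiv1$ modulo $\alpha_r$, then $c\equiv1$, and so $\psi_r\equiv1$.

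Suppose that $r\ga\ne\ga$. Then $V^H_\ga\cong V^H_{r\ga}$ by Proposition \ref{dualwall}(3) and Lemma \ref{monowall}. Every such isomorphism is $r$-linear by Lemma \ref{basis}, so the previous paragraph applies.

Suppose that $r\in W_\ga$. Then $V^H_\ga\cong Q\oplus Q$ by Proposition \ref{dualwall}(4) and Lemma \ref{monowall}. By Lemma \ref{basis}, $\End(Q)$ is a finite torsion-free algebra of rank one over the regular ring $S^r$, so it equals $S^r$. As $\Hom(Q,V^H_\ga)\cong S$, we get $V^H_\ga\cong S\otimes_{S^r}Q$. The automorphism $r\otimes1$ is $r$-linear and congruent to $1$ modulo $\alpha_r$. This gives both assertions.

Finally suppose only that $r\ga=\ga$. Then $\psi_r$ multiplies a generator of $\Hom(Q_i,V_\ga)$ by some $f_i\in F^\times$, with $f_1=1$. By $(\spadesuit)_3$ and the construction of $\psi_r$, the ratio $f_i/f_1$ is a unit times a power of $\alpha_r$. Since $\psi_r^2=1$, we have $f_i\,r(f_i)=1$. So $f_i$ is a unit. Thus $\psi_r$ preserves every $\Hom(Q_i,V_\ga)$, and it is an automorphism of $V_\ga$.
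\end{proof}

\begin{theorem}\label{equivalence}
There is an $R$-linear equivalence $\kappa\colon\cP\to\dP$ which commutes with $\cH$ and sends $C_\ga$ to $\dC_\ga$. It can be chosen to send $P(\de(\rho))$ to $\pi^*j_*\rho$ for one given $\rho\in\Xi_\ga$.
\end{theorem}

\begin{proof}
Let $\mathcal B$ be the algebra generated by a copy of $S$ for each $\ga$ in our orbit, the elements $\psi_u$, and the divided differences of Proposition \ref{integral}. It is the same subalgebra of the crossed product of $\prod_\ga F$ with $N$ on both sides, and it spans $\End(\bigoplus V_\ga)$ over $F$. Therefore
\[
Q\mapsto\bigoplus_\ga\Hom(Q,V_\ga)
\]
is a fully faithful contravariant functor to $\mathcal B$-modules. The images of $Q_1,\ldots,Q_n$ are pairwise non-isomorphic, and free of rank one over $S$ at each $\ga$.

We claim that there are at most $n$ such modules. Such a module is determined by its component at one $\ga$. As $p$ is not a torsion prime of $K_\ga^\circ$, the divided differences and $S$ generate the endomorphism ring of the free $S^{W_\ga}$-module $S$ \cite{De}. So this component is induced from a free $S^{W_\ga}$-module of rank one with a semilinear action of $\mathrm{Stab}_N(\ga)/W_\ga$. This group has order $n$, which is prime to $p$. So the module has a generator on which the group acts by a character, and the claim follows.

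Hence the two sides have the same essential image in $\mathcal B$-modules. Doing this for each orbit gives an equivalence $\Psi\colon\cP_J\to\dP_J$. It matches the functors $\Hom(-,V_\ga)$ with values in $S$-modules, hence the objects $V_\ga$ with their $S$-actions. It matches the two objects $Q_1$ by our normalisation of the $\psi_u$. Now apply Corollary \ref{reconstruct}.
\end{proof}

\section{Heredity implies evenness}

We can now prove Theorem \ref{main}. The next proposition follows the proof of \cite[Theorem 5.2]{Mc}, adapted to allow local systems. The bijection between summands and strata, which is a hypothesis there, is obtained during the induction.

\begin{proposition}\label{reverse}
The complex $\cL$ is even and $A$ is polynomial quasihereditary. There is a permutation $\tau$ of $\Gamma$, preserving $d$, such that $\kappa P(\de)$ is a parity sheaf $\cE_{\tau\de}$ as in Theorem \ref{main}, and $[\kappa X]=\tau[X]$ for all $X\in\cP$.
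\end{proposition}

\begin{proof}
Let $P=\kappa^{-1}\cL$, so that $\End(P)$ is the completion of $A$. Let $A_{<n}\subset A$ be the ideal of maps factoring through the objects $\kappa P(\de)$ with $d(\de)<n$. The completion of $A/A_{<n}$ is $\End(P_n)$. All statements below about graded modules may be checked after completion.

Let $U_n\subset\dG/\dB$ be the open union of the orbits of dimension at least $d_0+n$. We prove by induction that restriction gives an isomorphism
\begin{equation}\label{open}
A/A_{<n}\cong\Hom^\bullet(\cL|_{U_n},\cL|_{U_n}).
\end{equation}
For $n=0$ this holds because $\cL$ vanishes off $U_0$. Assume it for $n$, and let $i$ be the inclusion of the closed subset $U_n\setminus U_{n+1}$ in $U_n$.

Each $B_s$ raises the dimension of a support by at most one, and it does so only through a finite map. So the restriction of $B_{s_1}\cdots B_{s_n}\dC_\ga$ to $U_n$ is a sum of local systems on $U_n\setminus U_{n+1}$, in degree zero. By \eqref{open}, the objects $\kappa P(\de)$ with $d(\de)=n$ remain indecomposable and distinct on $U_n$. By \eqref{length}, they restrict to local systems $\check\chi_{\tau\de}$, where $\tau$ permutes the parameters with $d=n$.

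Under \eqref{open}, the spaces $\Hom^\bullet(i^*\cL,\check\chi_{\tau\de})$ and $\Hom^\bullet(\check\chi_{\tau\de},i^!\cL)$ correspond to $\Hom(P_n,\D(\de))$ and $\Hom(\D(\de),P_n)$. Both are free over $\End(\D(\de))$, the second by Proposition \ref{flag}. Both are even by Proposition \ref{even}. Hence $i^*\cL$ and $i^!\cL$ are sums of even shifts of local systems.

It follows that the map $\Hom^\bullet(\cL|_{U_n},i_*i^!\cL)\to A/A_{<n}$ is obtained from the evaluation map
\[
\bigoplus_{d(\de)=n}\Hom(\D(\de),P_n)\otimes_{S_\de}\D(\de)\to P_n.
\]
By Proposition \ref{flag} it is injective, with image $A_{<n+1}/A_{<n}$. The long exact sequence for the pair $(U_n,U_{n+1})$ now gives \eqref{open} for $n+1$.

We have shown along the way that $\cL$ is even and that the ideals $A_{<n}$ refine to a polynomial heredity chain. We have also shown that $\rk\Hom(X,\D(\de))$ is the multiplicity of $\check\chi_{\tau\de}$ in the stalk of $\kappa X$, which is the last assertion.
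\end{proof}

\begin{lemma}\label{tau}
The permutation $\tau$ is the identity.
\end{lemma}

\begin{proof}
We work on the dual side. The classes $[P(\de)]$ span $\Z\Gamma$, so $\tau$ commutes with each $b_s$. It preserves $d$, so it preserves $s$-succession. It fixes $\Gamma_0$ pointwise. Every other parameter is a successor, and the orbit of an $s$-successor is determined by $s$ and the orbit of its predecessor. By induction, $\tau\de$ and $\de$ always lie on the same orbit.

Let $\Sigma$ be the fixed set of $\tau$. Distinct $s$-predecessors of a parameter lie on distinct orbits, so $\Sigma$ is closed under taking predecessors. It is also closed under taking an $s$-successor when that is unique. Inspecting the three patterns of succession shows that $\Sigma$ is stable under the cross action.

By Theorem \ref{equivalence}, $\Sigma$ contains a parameter $\de(\rho)$ on the open orbit. By (V3) it contains all such parameters. Every other parameter has a successor, so $\Sigma=\Gamma$.
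\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) is Proposition \ref{reverse}. Nilpotent $A$-modules are the finite dimensional modules over $\dP$, so (2) follows from Theorem \ref{equivalence} and Lemma \ref{tau}. Part (3) is the equality $[P(\de)]=[\cE_\de]$, since $\cE_\de$ is even.
\end{proof}

\section{Application to decomposition numbers}

Identify the Grothendieck groups of $\cM_\Gamma$ over $\C$ and over $k$ by means of the objects $\bD(\de)$. The decomposition numbers of the block are defined by
\[
[L_\C(\zeta)]=\sum_{\de}d_{\zeta\de}[L(\de)].
\]
On the dual side, let $h_{\ep\zeta}$ be the total multiplicity of $\check\chi_\ep$ in the stalks of the complex intersection cohomology sheaf of $\zeta$. This is the value at $1$ of a Kazhdan--Lusztig--Vogan polynomial. Let ${}^ph_{\ep\de}$ be the corresponding multiplicity for $\cE_\de$.

\begin{corollary}
We have ${}^ph_{\ep\de}=\sum_\zeta h_{\ep\zeta}\,d_{\zeta\de}$. In particular, the simple perverse sheaves of a block all remain simple modulo $p$ if and only if the parity sheaves of the dual block have the same stalk multiplicities as the intersection cohomology sheaves in characteristic zero.
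\end{corollary}

\begin{proof}
Vogan's character duality \cite{V} states that $[\bD(\ep):L_\C(\zeta)]=h_{\ep\zeta}$. So the sum equals $[\bD(\ep):L(\de)]$, which is ${}^ph_{\ep\de}$ by Theorem \ref{main}(3). The second statement holds because the matrix $(h_{\ep\zeta})$ is invertible.
\end{proof}

\end{document}
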